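\documentclass{amsart}
\usepackage{amssymb,amsthm}

\title{Actions of higher rank lattices on arbitrary metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{case}{Case}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb{R}}
\def\fa{\mathfrak{a}}
\def\fg{\mathfrak{g}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\disp}{disp}

\begin{document}

\begin{abstract}
We show that in any isometric action of an irreducible higher rank
lattice on any metric space, the largest displacement of a point is
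comparable, at every scale, to its typical displacement. For lattices
in simple groups it follows that either orbits grow sublinearly, or
they contain large scale copies of all finite configurations in the
symmetric space. This extends hyperbolic rigidity to all spaces of
smaller asymptotic rank, and gives a fixed point theorem for injective
spaces. In rank one the comparison fails.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Rigidity theorems for a higher rank lattice $\Gamma$ usually begin by
fixing a class of spaces for it to act on. One can also leave the class open:
\begin{question}
What is true of every isometric action of $\Gamma$ on a metric space?
\end{question}
Actions on Gromov hyperbolic spaces are now understood. Manning
\cite{Man} showed that a Chevalley group of rank at least $2$ over a
ring of integers preserves a horoball whenever it acts on such a space,
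and conjectured a classification for irreducible lattices in general.
For lattices in Lie groups this was proved by Haettel \cite{Ha} and by
Bader, Caprace, Furman and Sisto \cite{BCFS}.

The obstacle to going further is that ergodic theory describes
\emph{typical} elements of $\Gamma$, whereas one wants to control
\emph{all} of them. In \cite{Ha,BCFS} negative curvature bridges the
gap. The same gap appears in the work of Brown, Fisher and Hurtado on
Zimmer's conjecture, where it is bridged by Ratner's theorems
\cite{BFH1} and, for non-uniform lattices, by an analysis of escape of
mass \cite{BFH2}. Our main theorem closes this gap for all actions and
all rates of growth at once.

Until Section \ref{s:rankone}, $G$ is a connected semisimple Lie group
with finite center, no compact factors and real rank $r\geq 2$, and
$\Gamma<G$ is an irreducible lattice, uniform or not. Let $S$ be a
finite symmetric generating set of $\Gamma$ containing $1$. Let
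$X=G/K$ be the symmetric space, with base point $o$, and put
\[ |g|=d_X(o,go),\qquad G_R=\{g\in G\mid |g|\leq R\},\qquad
\Gamma_R=\Gamma\cap G_R. \]

\begin{theorem}\label{t:main}
For every $\delta>0$ there is a $k=k(\Gamma,S,\delta)$ with the following
property. Let $\Gamma$ act by isometries on a metric space $Y$, let
$y\in Y$, and let $R\geq 0$. Then
\[ \max_{\gamma'\in\Gamma_R}d(y,\gamma'y)\ \leq\
 k\Bigl(d(y,\gamma y)+\max_{s\in S}d(y,sy)\Bigr) \]
for all but at most $\delta\,\#\Gamma_R$ of the elements
$\gamma\in\Gamma_R$.
\end{theorem}

Call an action \emph{sublinear} if
$\max_{\gamma\in\Gamma_R}d(y,\gamma y)=o(R)$. In a sublinear action no
element is hyperbolic, that is, every element has stable translation
length zero. Let $\kappa\colon G\to\fa$ be the Cartan projection and $W$
the Weyl group. A $W$--invariant seminorm $N$ on $\fa$ defines a Finsler
pseudometric $d_N(go,g'o)=N(\kappa(g^{-1}g'))$ on $X$. The next theorem
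is a form of superrigidity with no hypothesis on the target.

\begin{theorem}\label{t:super}
Let $\Gamma$ act by isometries on a metric space $Y$, and let $y\in Y$.
There is a $W$--invariant seminorm $N$ on $\fa$ so that:
\begin{enumerate}
\item\label{i:typ} For every $\epsilon>0$, the proportion of
$\gamma\in\Gamma_R$ with $|d(y,\gamma y)-d_N(o,\gamma o)|>\epsilon R$
tends to $0$ as $R\to\infty$.
\item\label{i:conf} For every $m$ and $\epsilon>0$, and all large $R$, if
$\{p_1,\dots,p_m\}\subset X$ has diameter at most $R$, then there are
$y_1,\dots,y_m\in\Gamma y$ with
$|d(y_i,y_j)-d_N(p_i,p_j)|\leq\epsilon R$ for all $i,j$.
\item\label{i:zero} $N=0$ if and only if the action is sublinear.
\end{enumerate}
If $G$ is simple, then $N$ is either zero or a norm.
\end{theorem}

\begin{corollary}\label{c:rank}
Suppose that $G$ is simple, and that no asymptotic cone of $Y$ contains
an isometric copy of an $r$--dimensional normed space. Then every
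isometric action of $\Gamma$ on $Y$ is sublinear.
\end{corollary}

A bound on the dimension at all scales gives more. For $G$ simple, let
$n(G)$ be the smallest size of a $W$--orbit of lines in $\fa^*$. Then
$n(G)\geq r$; for example $n(SL(3,\R))=3$, and $n(G)=120$ if $G$ is split
of type $E_8$. Dress's combinatorial dimension is recalled in Section
\ref{ss:coarse}. The spaces of combinatorial dimension less than $2$
are the subsets of $\R$--trees.

\begin{theorem}\label{t:fixed}
Suppose that $G$ is simple and that $Y$ has combinatorial dimension less
than $n(G)$. Then every isometric action of $\Gamma$ on $Y$ has bounded
orbits. If $Y$ is injective, there is a fixed point.
\end{theorem}

A few comments on these statements:
\begin{enumerate}
\item For hyperbolic $Y$, Corollary \ref{c:rank} recovers Haettel's
theorem for lattices in simple Lie groups. It applies equally to spaces
of asymptotic rank less than $r$ \cite{KL}, to spaces of asymptotic
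Assouad--Nagata dimension less than $r$ \cite{DH}, and to coarse median
spaces of rank less than $r$ \cite{Bow}. The action need not preserve
any structure besides the metric. Actions on horoballs \cite{Man} show
that ``sublinear'' cannot be replaced by ``bounded''.
\item Theorem \ref{t:fixed} is an analogue, for injective spaces and for all
lattices in $G$, of the fixed point theorems of Farb \cite{Fa} for
Chevalley groups acting on CAT$(0)$ spaces.
\item Parts \eqref{i:typ} and \eqref{i:conf} of Theorem \ref{t:super}
are subadditive ergodic theory, in the spirit of the shape theorems of
first passage percolation \cite{Bj}. The substance is in part
\eqref{i:zero}. When $d(y,\gamma y)$ measures the logarithmic size of
the derivative in a smooth action, that part is essentially the
averaging theorem of \cite{BFH1,BFH2}, which is the closest earlier result
we know. Our proof uses no measure classification, and
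Theorem \ref{t:main} also controls sublinear rates of growth, which
Lyapunov exponents do not see.
\end{enumerate}

\subsection{Dense sets and bounded generation}
Theorem \ref{t:main} is equivalent to a statement about $\Gamma$ alone.
It resembles the covering of a finite quasirandom group by a product of
dense subsets \cite{Gow}, although the ball $\Gamma_R$ is very far from
being closed under multiplication.

\begin{theorem}\label{t:bg}
For every $\delta>0$ there is a $k$ so that for every $R\geq0$ and every
$A\subseteq\Gamma_R$ with $\#A\geq\delta\,\#\Gamma_R$,
\[ \Gamma_R\subseteq (A\cup A^{-1}\cup S)^k. \]
\end{theorem}
Finite index subgroups show that $S$ cannot be omitted and that $k$
must depend on $\delta$. The \emph{upper density} of $T\subseteq\Gamma$ is
$\limsup_{R\to\infty}\#(T\cap\Gamma_R)/\#\Gamma_R$.

\begin{corollary}\label{c:density}
A set $T\subseteq\Gamma$ of positive upper density generates a subgroup
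of finite index, and the Cayley graph of this subgroup with respect to
$T$ has finite diameter.

In particular, if $\Gamma$ acts isometrically on $Y$ with unbounded
orbits, then $\{\gamma\mid d(y,\gamma y)\leq D\}$ has density zero for
every $D$.
\end{corollary}
The second statement is a version for lattices of Cornulier's theorem
\cite{Cor} that a continuous isometric action of a simple Lie group with
finite center is either bounded or proper.

\subsection{Outline}
Section \ref{s:prelim} collects known facts. In Section \ref{s:cocycle}
an action of $\Gamma$ is turned into a random pseudometric on $G$, and in
Section \ref{s:drift} the seminorm $N$ is constructed. Section
\ref{s:rigid} proves the results above. There are two steps. First, if
a small but definite fraction of the segments of some regular shape
have bounded cost, then so do most segments of every shape of comparable
size. Second, \emph{any} two points of $\Gamma o$ lie close to a random flat. We join
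them by going far out in this flat, half way around it, and back, and we
show that each leg of this detour is typical. Section \ref{s:rankone}
discusses rank one and states a conjecture.

\section{Preliminaries}\label{s:prelim}
\subsection{Metric geometry}\label{ss:coarse}
A \emph{length function} on $\Gamma$ is a map
$\ell\colon\Gamma\to[0,\infty)$ with $\ell(1)=0$,
$\ell(\gamma^{-1})=\ell(\gamma)$ and
$\ell(\gamma\gamma')\leq\ell(\gamma)+\ell(\gamma')$. These are exactly
the functions $d(y,\gamma y)$ coming from isometric actions. We call
$\ell$ \emph{normalized} if $\ell\leq1$ on $S$, so that $\ell$ is at most
the word length $|\cdot|_S$.

An \emph{asymptotic cone} of $Y$ is an ultralimit of pointed spaces
$(Y,d/t_m,y)$ with $t_m\to\infty$. It is a complete metric space.

\begin{definition}[\cite{Dr}; see \cite{JL} for this form]\label{d:dim}
Let $I=\{\pm1,\dots,\pm n\}$. A metric space $Y$ has \emph{combinatorial
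dimension less than $n$} if for all points $(y_i)_{i\in I}$ in $Y$ there
is a permutation $\sigma$ of $I$, other than $i\mapsto-i$, with
\[ \sum_{i\in I}d(y_i,y_{-i})\leq\sum_{i\in I}d(y_i,y_{\sigma(i)}). \]
\end{definition}
This condition on the distances is closed and invariant under scaling.

A metric space is \emph{injective} if $1$--Lipschitz maps into it always
extend from subspaces. We recall the injective hull from
\cite[Section 3]{La}. Let $\Delta(Y)$ be the set of
$f\colon Y\to\R$ with $f(x)+f(x')\geq d(x,x')$ for all $x,x'$, and let
$E(Y)$ be the set of those satisfying
$f(x)=\sup_{x'}(d(x,x')-f(x'))$. With the supremum metric, $E(Y)$ is
injective and complete. The map $x\mapsto d(x,\cdot)$ embeds $Y$
isometrically in $E(Y)$, and is onto if $Y$ is injective. The distance
from $f\in E(Y)$ to $x\in Y$ is $f(x)$. There is a retraction
\[ p\colon\Delta(Y)\to E(Y) \]
which does not increase supremum distances and commutes with all
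isometries of $Y$.

\begin{lemma}[\cite{Dr,JL}]\label{l:hull}
If $Y$ has combinatorial dimension less than $n$, so does $E(Y)$.
\end{lemma}
\begin{proof}
Let $f_i\in E(Y)$ for $i\in I$, and let $\epsilon>0$. The equation
defining $E(Y)$ gives points $y_i\in Y$ with
$d(y_i,y_{-i})\geq f_i(y_i)+\|f_i-f_{-i}\|+f_{-i}(y_{-i})-\epsilon$.
Also $d(y_i,y_j)\leq f_i(y_i)+\|f_i-f_j\|+f_j(y_j)$ for all $i,j$. Apply
Definition \ref{d:dim} to the $y_i$, cancel the terms $f_i(y_i)$, and let
$\epsilon\to0$.
\end{proof}

\subsection{Semisimple groups}
Let $\theta$ be the Cartan involution fixing $K$, and $\fa$ a Cartan
subspace of the Lie algebra $\fg$. Let $\Phi$ be the restricted root
system and $\fa^+$ a closed Weyl chamber. The Cartan projection
$\kappa(g)\in\fa^+$ is defined by $g\in Ke^{\kappa(g)}K$. It satisfies
$\|\kappa(g)\|=|g|$ and
$\|\kappa(g_1gg_2)-\kappa(g)\|\leq|g_1|+|g_2|$.

Let $U$ and $U^-$ be the unipotent subgroups given by the positive and
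negative roots, and let $L$ be the centralizer of $\fa$ in $G$. The product
maps from $U\times L\times U^-$ and from $L\times U^-\times U$ are
diffeomorphisms onto open subsets of $G$.

For each $\alpha\in\Phi$ choose $X_\alpha\in\fg_\alpha$ so that
$X_\alpha$, the coroot $\alpha^\vee$ and $-\theta X_\alpha$ form an
$\mathfrak{sl}_2$--triple. Let $G_\alpha$ be the corresponding
subgroup, and let $u_\alpha(s)=\exp(sX_\alpha)$. The group $G_\alpha$
commutes with $e^H$ whenever $\alpha(H)=0$. A computation in $SL(2,\R)$
shows that for $|s|\geq1$,
\begin{equation}\label{e:sl2}
u_\alpha(s)\in Ke^{t\alpha^\vee}K\quad\text{with}\quad t=\log|s|+O(1).
\end{equation}

Below, $C$ denotes a constant which may change from line to line.

\begin{lemma}\label{l:volume}
We have $\vol(G_{R+2})\leq C\vol(G_R)$ for $R\geq1$. Moreover, there is an
$\epsilon_0>0$ so that the proportion of $g\in G_R$ with
$\alpha(\kappa(g))\geq\epsilon_0R$ for all simple roots $\alpha$ tends
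to $1$.
\end{lemma}
\begin{proof}
Cover the ball of radius $3$ about $o$ by finitely many unit balls. This
shows that a fixed number of translates of $G_R$ cover $G_{R+2}$.

Let $2\rho$ be the sum of the positive roots, with multiplicity. In
Cartan coordinates Haar measure has density
$\prod_{\alpha>0}\sinh(\alpha(H))^{\dim\fg_\alpha}$. This is at most
$e^{2\rho(H)}$, and is comparable to it away from the walls. The maximum
of $\rho$ on the unit ball is attained at a single point, which is
interior to $\fa^+$. So $\vol(G_R)\geq C^{-1}e^{2\|\rho\|R}$ for large
$R$, while for small $\epsilon_0$ the exceptional set has smaller
exponential growth rate.
\end{proof}

\subsection{Lattices}
Let $Z=\Gamma\backslash G$, with its right $G$--action and invariant
probability measure $\mu$. Normalize $\vol$ to be compatible with $\mu$.
The \emph{height} of $z=\Gamma g$ is
$h(z)=\min_{\gamma\in\Gamma}|\gamma g|$. We use the following known
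results.

\begin{theorem}\label{t:known}\leavevmode
\begin{enumerate}
\item\label{k:lmr} {\rm\cite{LMR}} $|\gamma|_S\leq C(1+|\gamma|)$ for all
$\gamma\in\Gamma$.
\item\label{k:int} {\rm\cite{KM,Sh}} $h\in L^1(Z,\mu)$.
\item\label{k:count} {\rm\cite{EM}} $\#\Gamma_R/\vol(G_R)\to1$ as
$R\to\infty$.
\item\label{k:mix} {\rm\cite{KM,KS}} There are $\eta>0$ and an
$L^2$--Sobolev norm $\|\cdot\|_{\rm Sob}$, defined by left invariant
differential operators, so that for $f_1,f_2\in C_c^\infty(Z)$ and $g\in G$,
\[ \Bigl|\int f_1(zg)f_2(z)\,d\mu-\int f_1\,d\mu\int f_2\,d\mu\Bigr|
\leq Ce^{-\eta|g|}\|f_1\|_{\rm Sob}\|f_2\|_{\rm Sob}. \]
\end{enumerate}
\end{theorem}
Part \eqref{k:mix}, exponential mixing, implies that $e^H$ acts
ergodically on $Z$ for every $H\neq0$. It has two further consequences.

\begin{lemma}\label{l:expand}
Let $\alpha\in\Phi$ and $\delta,\epsilon>0$. There is a compact
$Q\subset G_\alpha$ so that whenever $\mu(E)\geq\delta$, the set $zQ$
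meets $E$ for all $z$ outside a set of measure at most $\epsilon$.
\end{lemma}
\begin{proof}
Let $\pi$ be the representation of $G_\alpha$ on the functions of mean
zero in $L^2(Z)$. By exponential mixing, a dense set of vectors have
matrix coefficients in $L^q(G_\alpha)$ for a fixed $q<\infty$. So a
tensor power of $\pi$ is tempered \cite{CHH}. As $G_\alpha$ is not
amenable, $\pi$ has no almost invariant vectors. Thus
$\|\pi(\nu)\|<1$ for some compactly supported probability measure $\nu$,
and after taking a convolution power, $\|\pi(\nu)\|\leq\delta\epsilon$.
Let $Q$ be the support of $\nu$, and let $E'$ be the set where
$\int 1_E(zg)\,d\nu(g)$ vanishes. Pairing this function with $1_{E'}$
gives $\mu(E)\mu(E')\leq\delta\epsilon$.
\end{proof}

\begin{lemma}\label{l:equi}
There is an $\eta_1>0$ with the following property. Let $z$ be a random
point of $Z$ with density $f\in C_c^\infty(Z)$, let $\alpha\in\Phi$, and
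let $s$ be independent of $z$ and uniform in $[0,\tau]$, where $\tau\geq1$.
Then for every Borel set $E$,
\[ \mathbb{P}(zu_\alpha(s)\in E)\leq\mu(E)+C\tau^{-\eta_1}\|f\|_{\rm Sob}. \]
\end{lemma}
\begin{proof}
The density of $zu_\alpha(s)$ is
$f_\tau=\frac1\tau\int_0^\tau f(\,\cdot\,u_\alpha(-s))\,ds$. By exponential
mixing and \eqref{e:sl2}, for some $0<\eta_1<1/2$ we have
\[ \|f_\tau-1\|_2^2\leq \frac{C\|f\|_{\rm Sob}^2}{\tau^2}
\int_0^\tau\!\!\int_0^\tau(1+|s-s'|)^{-2\eta_1}ds\,ds'
\leq C\tau^{-2\eta_1}\|f\|_{\rm Sob}^2.\qedhere \]
\end{proof}

\section{The induced cocycle}\label{s:cocycle}
Choose, in a Borel way, an element of least norm in each coset
$\Gamma g$, and write it as $\phi(g)^{-1}g$ with $\phi(g)\in\Gamma$. Then
$\phi(\gamma g)=\gamma\phi(g)$ and $|\phi(g)|\leq2|g|$.

\begin{definition}
Let $\ell$ be a normalized length function. Define a left
$\Gamma$--invariant pseudometric on $G$, and a function on $Z\times G$, by
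\[ d_\ell(x,x')=\ell\bigl(\phi(x)^{-1}\phi(x')\bigr),\qquad
c(\Gamma x,g)=d_\ell(x,xg). \]
We call $c(z,g)$ the \emph{cost} of $g$ at $z$.
\end{definition}
The triangle inequality and symmetry say that
\begin{equation}\label{e:cocycle}
c(z,gg')\leq c(z,g)+c(zg,g'),\qquad c(zg,g^{-1})=c(z,g).
\end{equation}
If $z=\Gamma x$, then
$|\phi(x)^{-1}\phi(xg)|\leq h(z)+|g|+h(zg)\leq2h(z)+2|g|$. So Theorem
\ref{t:known}\eqref{k:lmr} gives, with $C$ independent of $\ell$,
\begin{align}
c(z,g)&\leq C(1+h(z)+|g|),\label{e:bound}\\
|d_\ell(x,\gamma x')-\ell(\gamma)|&\leq C(1+|x|+|x'|).\label{e:near}
\end{align}
The next lemma converts counting in $\Gamma$ into measure on $Z\times G$.
Fix an open neighborhood $O\subset G_1$ of the identity whose translates
$\gamma O$ are disjoint.

\begin{lemma}\label{l:count}
For $A\subseteq\Gamma_R$, the set of pairs
$(z,g)=(\Gamma x,x^{-1}\gamma x')$ with $x,x'\in O$ and $\gamma\in A$ lies in
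$Z\times G_{R+2}$ and has measure $\vol(O)^2\#A$. For each such pair,
$|c(z,g)-\ell(\gamma)|\leq C$ and $\|\kappa(g)-\kappa(\gamma)\|\leq2$.
\end{lemma}
\begin{proof}
The set $O$ injects into $Z$, and for fixed $x$ the sets
$x^{-1}\gamma O$ are disjoint. Since $c(z,g)=d_\ell(x,\gamma x')$, the
estimate on the cost is \eqref{e:near}.
\end{proof}

\subsection{Cheap sequences}
To obtain constants which do not depend on the action, we consider a
sequence of normalized length functions $\ell_n$, with pseudometrics
$d_n$ and costs $c_n$. A sequence of nonnegative random variables $F_n$ is
\emph{tight} if
$\lim_{D\to\infty}\limsup_n\mathbb{P}(F_n>D)=0$. A finite sum of
tight sequences is tight. Functions on $Z$ are regarded as random
variables using $\mu$.

\begin{definition}
A sequence $(g_n)$ in $G$ is \emph{cheap} if $c_n(\cdot,g_n)$ is tight.
It is \emph{partly cheap} if
$\liminf_n\mu\{z\mid c_n(z,g_n)\leq D\}>0$ for some $D$.
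\end{definition}

\begin{lemma}\label{l:group}
The cheap sequences form a group under termwise multiplication, which
contains all bounded sequences. The product of a partly cheap sequence
and a cheap sequence, in either order, is partly cheap.
\end{lemma}
\begin{proof}
This follows from \eqref{e:cocycle}, \eqref{e:bound} and the invariance
of $\mu$.
\end{proof}
In particular, both properties depend only on $\kappa(g_n)$ up to bounded
error.

\begin{lemma}\label{l:singular}
Let $\beta\in\Phi$ and $H_n\in\ker\beta$. If $(e^{H_n})$ is partly
cheap, then it is cheap.
\end{lemma}
\begin{proof}
Write $g_n=e^{H_n}$. Choose $D$ and $\delta>0$ so that
$E_n=\{z\mid c_n(z,g_n)\leq D\}$ has measure at least $\delta$ for large
$n$. Given $\epsilon>0$, let $Q\subset G_\beta$ be as in Lemma
\ref{l:expand}. If $q\in Q$ and $zq\in E_n$, then, as $q$ commutes with $g_n$,
\[ c_n(z,g_n)\leq c_n(z,q)+c_n(zq,g_n)+c_n(zg_n,q)
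\leq D+C_Q\bigl(1+h(z)+h(zg_n)\bigr). \]
This holds outside a set of measure $\epsilon$, and the right hand side
is tight. Since $\epsilon$ is arbitrary, $c_n(\cdot,g_n)$ is tight.
\end{proof}

Cheapness concerns segments which start at a $\mu$--random point. We will
apply it to segments which only stay close to such segments.

\begin{lemma}\label{l:shadow}
Let $(g_n)$ be cheap, and let $x_n$ and $w_n$ be random elements of $G$.
Suppose that
\begin{enumerate}
\item $w_n$ and $g_n^{-1}w_ng_n$ lie in a fixed compact set, and
\item $\mathbb{P}(\Gamma x_nw_n\in E)\leq C\mu(E)+\epsilon_n$ for all
Borel $E\subseteq Z$, where $\epsilon_n\to0$.
\end{enumerate}
Then $d_n(x_n,x_ng_n)$ is tight.
\end{lemma}
\begin{proof}
Put $z_n=\Gamma x_nw_n$. Going from $x_n$ to $x_ng_n$ by way of $x_nw_n$
and $x_nw_ng_n$,
\begin{align*}
d_n(x_n,x_ng_n)&\leq c_n(z_n,w_n^{-1})+c_n(z_n,g_n)
 +c_n(z_ng_n,g_n^{-1}w_n^{-1}g_n)\\
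&\leq c_n(z_n,g_n)+C\bigl(1+h(z_n)+h(z_ng_n)\bigr).
\end{align*}
The last expression would be tight if $z_n$ had law $\mu$. By the
second hypothesis it is tight for the actual law of $z_n$.
\end{proof}

\section{Typical displacement and the seminorm}\label{s:drift}
In this section $\Gamma$ acts on $Y$, and $\ell(\gamma)=d(y,\gamma y)$.
After rescaling $Y$ we may assume that $\ell$ is normalized.

\begin{proposition}\label{p:norm}
There is a $W$--invariant seminorm $N$ on $\fa$ so that
\[ \sup_{g\in G_R}\bigl\|c(\cdot,g)-N(\kappa(g))\bigr\|_{L^1(Z)}=o(R). \]
It satisfies parts \eqref{i:typ} and \eqref{i:conf} of Theorem
\ref{t:super}.
\end{proposition}
\begin{proof}
By \eqref{e:cocycle}, \eqref{e:bound} and the integrability of $h$, the
function $F(g)=\int c(z,g)\,d\mu$ is symmetric, subadditive and at most
$C(1+|g|)$. So $N(H)=\lim_{t\to\infty}F(e^{tH})/t$ exists and is a
seminorm. It is $W$--invariant because $F$ is bounded on $K$. By
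Kingman's subadditive ergodic theorem and the ergodicity of $e^H$,
\begin{equation}\label{e:kingman}
\tfrac1j\,c(\cdot,e^{jH})\to N(H)\quad\text{almost everywhere and in }L^1.
\end{equation}
Next, \eqref{e:cocycle} implies
\[ \int|c(z,g_1gg_2)-c(zg_1,g)|\,d\mu\leq F(g_1)+F(g_2). \]
Fix a finite $\epsilon$--net in the unit ball of $\fa$, and let
$j=\lceil R\rceil$. Every $g\in G_R$ can be written as $k_1e^{jH}g_2$,
with $k_1\in K$, $H$ in the net, $\|\kappa(g)-jH\|\leq\epsilon j$ and
$|g_2|\leq\epsilon j$. So the supremum in the statement is at most
$C\epsilon R+o(R)$, for every $\epsilon>0$.

For part \eqref{i:typ}, let $A$ be the set of exceptional
$\gamma\in\Gamma_R$. Lemma \ref{l:count} gives
\[ \vol(O)^2\,\#A\,(\epsilon R-C)\leq
\int_{G_{R+2}}\|c(\cdot,g)-N(\kappa(g))\|_1\,dg=o(R)\vol(G_{R+2}). \]
Hence $\#A=o(\#\Gamma_R)$, by Lemma \ref{l:volume} and Theorem
\ref{t:known}\eqref{k:count}.

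For part \eqref{i:conf}, write $p_i=g_io$. If $R$ is large in terms of
$m$ and $\epsilon$, then
\[ \int\sum_{i,j}\bigl|c(zg_i,g_i^{-1}g_j)-d_N(p_i,p_j)\bigr|\,d\mu
\leq\epsilon R. \]
Choose $z=\Gamma x$ where the integrand is at most $\epsilon R$, and put
$y_i=\phi(xg_i)y$. Then $d(y_i,y_j)=c(zg_i,g_i^{-1}g_j)$.
\end{proof}

\section{Rigidity in higher rank}\label{s:rigid}
In the next two propositions, $(\ell_n)$ is a sequence of normalized length
functions and $R_n\to\infty$.

\subsection{From some segments to most segments}
The first proposition rests on Mautner's contraction argument, which is
used for lengths on $G$ itself in \cite{Cor}.

\begin{proposition}\label{p:most}
Suppose that $a_n=e^{H_n}$ is partly cheap, where
$\alpha(H_n)\geq\epsilon_0R_n$ for all simple roots $\alpha$. Then every
sequence $(g_n)$ with $|g_n|=O(R_n)$ is cheap.
\end{proposition}
\begin{proof}
Call $\xi\in\fa$ \emph{good} if $(e^{t_n\xi})$ is cheap whenever
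$0\leq t_n\leq\epsilon_0R_n$. It suffices to show that the good vectors
span $\fa$. For then $e^{\kappa(g_n)}$ is a product of a bounded number of
elements $e^{\pm t_n\xi}$ of this kind, and Lemma \ref{l:group} applies.
Note that the set of good vectors is $W$--invariant.

Choose $D$ and $\delta>0$ so that, for large $n$, the set
\[ E_n=\{z\mid c_n(z,a_n)\leq D\text{ and }h(za_n)\leq D\} \]
has measure at least $\delta$. Fix an integer $J\geq4/\delta$ and a
sequence $0\leq t_n\leq\epsilon_0R_n$. For a simple root $\alpha$, put
$v_\alpha=u_\alpha(e^{t_n})$, suppressing the index $n$. For
$1\leq j\leq J$ the elements
$a_n^{-1}v_\alpha^ja_n=u_\alpha(je^{t_n-\alpha(H_n)})$ are bounded. So if
$z$ and $zv_\alpha^j$ both lie in $E_n$, then
\begin{equation}\label{e:mautner}
c_n(z,v_\alpha^j)\leq c_n(z,a_n)+c_n(za_n,a_n^{-1}v_\alpha^ja_n)
+c_n(zv_\alpha^j,a_n)\leq D',
\end{equation}
with $D'$ independent of $n$.

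Such returns are plentiful. For any $v\in G$, the set of $z\in E_n$ for
which none of $zv,\dots,zv^J$ lies in $E_n$ has $J$ disjoint translates.
So it has measure at most $\delta/4$.

\begin{case}
$\Phi$ is not of type $A_2$.
\end{case}
Let $\alpha$ be simple. For large $n$ there is a $j_n\in\{1,\dots,J\}$ so that
$z$ and $zv_\alpha^{j_n}$ both lie in $E_n$ for a set of $z$ of measure at least
$\delta/(2J)$. By \eqref{e:mautner}, $(v_\alpha^{j_n})$ is partly cheap,
and by \eqref{e:sl2} so is $(e^{t_n\alpha^\vee})$. In a root system of
rank at least $2$ other than $A_2$, every root is orthogonal to some
root. (This is clear for reducible systems, and is seen by inspection for
irreducible ones.) Thus $(e^{t_n\alpha^\vee})$ is cheap by Lemma
\ref{l:singular}. So the simple coroots are good, and they span $\fa$.

\begin{case}
$\Phi$ is of type $A_2$.
\end{case}
Let $\alpha$ and $\beta$ be the simple roots. For large $n$ there are
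$i,j\in\{1,\dots,J\}$, depending on $n$, so that $zv_\alpha^{-i}$, $z$ and
$zv_\beta^{j}$ all lie in $E_n$ for a set of $z$ of measure at least
$\delta/(2J^2)$. Applying \eqref{e:mautner} twice shows that
$(v_\alpha^iv_\beta^j)$ is partly cheap.

None of $\alpha-\beta$, $2\alpha+\beta$, $\alpha+2\beta$ is a root. So the
$\mathfrak{sl}_2$--triples of $\alpha$ and $\beta$ satisfy the Serre
relations, and generate a copy of $\mathfrak{sl}(3,\R)$. In this copy
$\fa$ is the diagonal subalgebra and $\theta$ is minus the transpose. We can
therefore compute the Cartan projection in $SL(3,\R)$. With $s=e^{t_n}$,
\[ v_\alpha^iv_\beta^j=
\begin{pmatrix}1&is&ijs^2\\0&1&js\\0&0&1\end{pmatrix},\qquad
(v_\alpha^iv_\beta^j)^{-1}=
\begin{pmatrix}1&-is&0\\0&1&-js\\0&0&1\end{pmatrix}. \]
These matrices have norms comparable to $s^2$ and $s$. Hence
$\kappa(v_\alpha^iv_\beta^j)=t_n\xi+O(1)$, where
$\xi=\mathrm{diag}(2,-1,-1)$. Since $\beta(\xi)=0$, Lemma
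\ref{l:singular} shows that $\xi$ is good. Its $W$--orbit spans $\fa$.
\end{proof}

\subsection{From most segments to all segments}
The next proposition is the heart of the paper. Passing between opposite
chambers through adjacent ones is familiar from proofs of superrigidity
by boundary theory (compare \cite{BCFS}). Here it is done at a finite
distance, proportional to $R_n$.

\begin{proposition}\label{p:all}
Suppose that every sequence $(g_n)$ with $|g_n|=O(R_n)$ is cheap. Then
$\ell_n(\gamma_n)$ is bounded for every sequence
$\gamma_n\in\Gamma_{R_n}$.
\end{proposition}
\begin{proof}
We mostly suppress the index $n$, and ``bounded'' means contained in a
compact set independent of $n$. Write $\gamma_n=k_1ak_2$ with
$k_1,k_2\in K$ and $a=e^H$, where $H\in\fa^+$ and $\|H\|\leq R_n$.

Let $u,u'\in U$, $b\in L$ and $v\in U^-$ be independent random elements
with smooth, compactly supported densities which do not depend on $n$.
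Put
\[ x=k_1\,u\,b\,(ava^{-1}),\qquad\text{so that}\qquad
xa=\gamma_nk_2^{-1}\,(a^{-1}ua)\,b\,v. \]
Because $H\in\fa^+$, the elements $ava^{-1}$ and $a^{-1}ua$ are bounded.
So $x$ and $\gamma_n^{-1}xa$ are bounded, and \eqref{e:near} gives
$\ell_n(\gamma_n)\leq d_n(x,xa)+C$. The left side is not random. It
therefore suffices to show that $d_n(x,xa)$ is tight.

The restriction of $\Ad(a)$ to the Lie algebra of $U^-$ has norm at most
$1$, and its inverse has norm at most $e^{CR_n}$. Using the coordinates
$U\times L\times U^-$, we see that $x$ has a smooth density on $G$, whose
derivatives up to any fixed order are at most $Ce^{CR_n}$. Its support is
bounded, so projects to $Z$ with bounded multiplicity. Hence the density
$f$ of $\Gamma x$ satisfies
\begin{equation}\label{e:sob}
\|f\|_{\rm Sob}\leq C_1e^{C_1R_n}
\end{equation}
for a constant $C_1$. Fix $M>C_1/\eta_1$, with $\eta_1$ as in Lemma
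\ref{l:equi}, and put $T=MR_n$.

We now describe the detour. Let $\xi\in\fa$ be the vector on which every
simple root takes the value $1$. The longest element $\sigma_0$ of $W$
sends $\xi$ to $-\xi$. Choose $\sigma_0,\sigma_1,\dots,\sigma_m=1$ in $W$
so that each $s_i=\sigma_i^{-1}\sigma_{i+1}$ is a simple reflection. Put
\[ P_i=T\sigma_i\xi\quad(0\leq i<m),\qquad P_m=H+T\xi. \]
The detour is
\[ x,\quad xe^{-T\xi}=xe^{P_0},\quad xe^{P_1},\quad\dots,\quad
xe^{P_m}=xae^{T\xi},\quad xa. \]
It has $m+2$ legs. Each is right multiplication by a non-random element of
norm $O(R_n)$, and so by a cheap sequence. We apply Lemma
\ref{l:shadow} to each leg.

\begin{claim}
$d_n(x,xe^{-T\xi})$ and $d_n(xa,xae^{T\xi})$ are tight.
\end{claim}
For the first, take $w=(ava^{-1})^{-1}v$. This is a bounded element of
$U^-$, so $e^{T\xi}we^{-T\xi}$ is bounded too. The element $xw=k_1ubv$ is
bounded and has uniformly bounded density on $G$. So the law of
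$\Gamma xw$ is at most $C\mu$.

For the second, take $w=u'$. Both $w$ and $e^{-T\xi}we^{T\xi}$ are
bounded, and $\Gamma xaw=\Gamma k_2^{-1}(a^{-1}ua)\,bvu'$. The element
$bvu'$ has a bounded, compactly supported density on $G$ and is
independent of $u$. Conditioning on $u$, we see that the law of $\Gamma xaw$
is at most $C\mu$. The claim follows from Lemma \ref{l:shadow}.

\begin{claim}
$d_n(xe^{P_i},xe^{P_{i+1}})$ is tight for $0\leq i<m$.
\end{claim}
As the rank is at least $2$, there is a simple root $\alpha$ other than
the one defining $s_i$. The root $s_i\alpha$ is positive. Put
$\beta=\sigma_i\alpha=\sigma_{i+1}(s_i\alpha)$. Then
$\beta(\sigma_i\xi)=1$ and $\beta(\sigma_{i+1}\xi)\geq1$. If $i+1=m$,
then $\beta$ is positive, so also $\beta(H)\geq0$. In all cases
\[ \beta(P_i)\geq T\quad\text{and}\quad\beta(P_{i+1})\geq T. \]
Let $s$ be uniform in $[0,e^T]$ and independent of $x$. Put
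$g=e^{P_{i+1}-P_i}$ and $w=e^{-P_i}u_\beta(s)e^{P_i}$. Then
\[ w=u_\beta(se^{-\beta(P_i)})\quad\text{and}\quad
g^{-1}wg=u_\beta(se^{-\beta(P_{i+1})}) \]
are bounded. Moreover $\Gamma xe^{P_i}w=\Gamma xu_\beta(s)e^{P_i}$. By Lemma
\ref{l:equi}, \eqref{e:sob} and the invariance of $\mu$,
\[ \mathbb{P}(\Gamma xe^{P_i}w\in E)\leq\mu(E)+Ce^{(C_1-\eta_1M)R_n} \]
for every Borel set $E$. The error term tends to $0$ by the choice of $M$,
so Lemma \ref{l:shadow} proves the claim.

By the two claims and the triangle inequality, $d_n(x,xa)$ is tight.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{t:bg}]
Suppose that the theorem fails for some $\delta$. Then there are $R_n$,
sets $A_n\subseteq\Gamma_{R_n}$ with $\#A_n\geq\delta\,\#\Gamma_{R_n}$, and
$\gamma_n\in\Gamma_{R_n}$ with $\ell_n(\gamma_n)>n$, where $\ell_n$ is word
length with respect to $A_n\cup A_n^{-1}\cup S$. Each $\ell_n$ is
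normalized. Since each $\Gamma_R$ is finite, $R_n\to\infty$.

By Lemmas \ref{l:count} and \ref{l:volume} and Theorem
\ref{t:known}\eqref{k:count}, there is a $\delta'>0$ so that, for large $n$,
we have $c_n\leq C$ on a subset of $Z\times G_{R_n+2}$ of measure at least
$2\delta'\vol(G_{R_n+2})$. By Fubini's theorem and Lemma \ref{l:volume},
for large $n$ there is a $g_n$ with
\[ \mu\{z\mid c_n(z,g_n)\leq C\}\geq\delta'\quad\text{and}\quad
\alpha(\kappa(g_n))\geq\epsilon_0R_n\text{ for all simple }\alpha. \]
Discard the remaining $n$. The sequence $(e^{\kappa(g_n)})$ is partly cheap,
so Propositions \ref{p:most} and \ref{p:all} show that $\ell_n(\gamma_n)$ is
bounded. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Take $k$ from Theorem \ref{t:bg}, and let $A$ be the set of
$\gamma\in\Gamma_R$ for which the inequality fails. If
$\#A>\delta\,\#\Gamma_R$, then each element of $\Gamma_R$ is a product of
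$k$ elements of $A\cup A^{-1}\cup S$. But then the inequality holds for
the $\gamma\in A$ which moves $y$ farthest.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:density}]
Let $\Lambda=\langle T\rangle$, let $\pi$ be the representation of $G$ on
$L^2(\Lambda\backslash G)$, and let $f$ be the indicator function of the
image of $O$. As in Lemma \ref{l:count},
\[ \int_{G_{R+2}}\langle\pi(g)f,f\rangle\,dg\geq
\vol(O)^2\,\#(T\cap\Gamma_R). \]
By Lemma \ref{l:volume}, $\langle\pi(g)f,f\rangle$ stays away from zero
along some sequence tending to infinity in every simple factor of $G$.
The Howe--Moore theorem \cite{HM} then gives a nonzero $G$--invariant
vector. So $\Lambda$ has finite covolume, and hence finite index in
$\Gamma$.

Now apply Theorem \ref{t:bg} to the lattice $\Lambda$ and the sets
$T\cap\Gamma_R$, along a sequence of radii realizing the upper density.
The finitely many generators of $\Lambda$ are words in $T$, so $\Lambda$
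has finite diameter with respect to $T$. Finally, if $d(y,\gamma y)$ is
bounded on $T$, then it is bounded on $\Lambda$, and so on $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:super}]
Take $N$ from Proposition \ref{p:norm}. Suppose that $N=0$, and let
$\epsilon>0$. For large $R$, part \eqref{i:typ} shows that
$d(y,\gamma y)\leq\epsilon R$ for more than half of $\Gamma_R$. Theorem
\ref{t:main} with $\delta=1/2$ gives $d(y,\gamma y)\leq k(\epsilon R+C)$ on
all of $\Gamma_R$. As $k$ does not depend on $\epsilon$, the action is
sublinear. Conversely, if the action is sublinear, then
$c(z,e^{jH})=o(j)$ for every $z$ and $H$, so $N=0$ by \eqref{e:kingman}.

If $G$ is simple, then $W$ acts irreducibly on $\fa$, so the kernel of $N$
is $0$ or $\fa$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:rank}]
If the action is not sublinear, then $N$ is a norm. Let
$H_1,H_2,\dots$ be dense in $\fa$. For each $m$, apply Theorem
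\ref{t:super}\eqref{i:conf} to the points $e^{t_mH_i}o$, $i\leq m$, with
$t_m\geq m$ large. We obtain $y^m_1,\dots,y^m_m\in\Gamma y$ with
\[ |d(y^m_i,y^m_j)/t_m-N(H_i-H_j)|\leq1/m. \]
After translating we may assume that $y^m_1=y$. These points define an
isometric embedding of a dense subset of $(\fa,N)$ in an asymptotic cone
of $Y$. It extends to $\fa$ by completeness.
\end{proof}

Theorem \ref{t:fixed} needs one more lemma.

\begin{lemma}\label{l:dimsub}
If $G$ is simple, then every isometric action of $\Gamma$ on a space of
combinatorial dimension less than $n=n(G)$ is sublinear.
\end{lemma}
\begin{proof}
Otherwise $N$ is a norm, and by Theorem \ref{t:super}\eqref{i:conf} the space
$(\fa,N)$ has combinatorial dimension less than $n$. Choose a point of the
unit sphere of $N$ with a unique supporting functional. Among its
$W$--translates are points $v_1,\dots,v_n$ whose supporting functionals
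span distinct lines. Put $v_{-i}=-v_i$. If $N(v_i-v_j)=2$, then $v_i$ and
$-v_j$ have a common supporting functional, so $j=-i$. Thus
$\sum_iN(v_i-v_{\sigma(i)})<\sum_iN(v_i-v_{-i})$ for every permutation
$\sigma$ other than $i\mapsto-i$. This contradicts Definition
\ref{d:dim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:fixed}]
By Lemma \ref{l:hull} we may replace $Y$ by $E(Y)$. So assume that $Y$ is
injective and that there is no fixed point. Then
$\disp(y)=\max_{s\in S}d(y,sy)$ is positive everywhere. We use a standard
rescaling argument, as in \cite{Sh}. For each $j$ there is a point $y_j$ so that,
with $D_j=\disp(y_j)$,
\begin{equation}\label{e:min}
\disp(y)\geq D_j/2\quad\text{whenever}\quad d(y,y_j)\leq jD_j.
\end{equation}
Otherwise we could halve the displacement repeatedly along a Cauchy
sequence, whose limit would be fixed.

The length functions $\ell_j(\gamma)=d(y_j,\gamma y_j)/D_j$ are normalized.
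A subsequence converges pointwise to a length function $\ell$. The metric
space obtained from the pseudometric $\ell(\gamma^{-1}\gamma')$ on $\Gamma$
has combinatorial dimension less than $n(G)$, since this is a closed
condition. By Lemma \ref{l:dimsub} and the inequality
$|\gamma|\leq C|\gamma|_S$, there is an integer $q\geq1$ with $\ell<q/4$ on $S^q$.
Choose $j\geq q$ so that $\ell_j<q/4$ on $S^q$. Then
$\ell_j(\gamma)\leq(|\gamma|_S+q)/4$ for all $\gamma$. Define
\[ f(x)=\sup_{\gamma\in\Gamma}
\Bigl(d(x,\gamma y_j)-\tfrac14D_j|\gamma|_S\Bigr),\qquad x\in Y. \]
We have $d(x,y_j)\leq f(x)\leq d(x,y_j)+qD_j/4$, so $f\in\Delta(Y)$.
Each $s\in S$ moves $f$ by at most $D_j/4$ in the supremum metric. Hence
the point $y=p(f)\in E(Y)=Y$ satisfies $d(y,y_j)\leq qD_j/4$ and
$\disp(y)\leq D_j/4$. This contradicts \eqref{e:min}.
\end{proof}

\section{Remarks on rank one and on dimension}\label{s:rankone}
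In rank one a flat is a line, and there is no way around it. The
conclusion of Theorem \ref{t:main} fails along with its proof.

\begin{proposition}
Let $\Gamma$ be a uniform lattice in a simple Lie group of rank one with
finite center. There is a length function $\ell$ on $\Gamma$ which is not
sublinear, although for every $\epsilon>0$ the proportion of
$\gamma\in\Gamma_R$ with $\ell(\gamma)>\epsilon R$ tends to $0$.
\end{proposition}
\begin{proof}
By \cite{EF} there is a nonzero homogeneous quasi-morphism $q$ on
$\Gamma$. Let $D$ be its defect, and put $\ell(\gamma)=|q(\gamma)|+D$ for
$\gamma\neq1$. This is a length function, and it grows linearly along
the powers of any element on which $q$ is nonzero.

Proposition \ref{p:norm} makes no use of higher rank when $\Gamma$ is
uniform, so it suffices to show that $N=0$. Put
$b(\Gamma x,g)=q(\phi(x)^{-1}\phi(xg))$. Then $b+D$ is a subadditive
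cocycle, so $b(\cdot,e^{jH})/j$ converges in $L^1$ to a constant
$\lambda(H)$, and $N(H)=|\lambda(H)|$. Since $q(\gamma^{-1})=-q(\gamma)$,
we have $\lambda(-H)=-\lambda(H)$. Since $e^{-H}$ is conjugate to $e^H$ by
an element of $K$, we also have $\lambda(-H)=\lambda(H)$. So $N=0$.
\end{proof}

Finally we return to higher rank. Manning's Property (QFA)
\cite{Man} asks that every action on a quasi-tree have bounded orbits, and
quasi-trees have asymptotic dimension at most one. Corollary
\ref{c:rank} and Theorem \ref{t:fixed} suggest the following higher
dimensional version, which we have not been able to prove. By Corollary
\ref{c:density}, it would be enough to bound the displacement on a set of
positive upper density.

\begin{conjecture}
If $G$ is simple of rank $r\geq2$, then every isometric action of
$\Gamma$ on a metric space of asymptotic dimension less than $r$ has
bounded orbits.
\end{conjecture}

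\begin{thebibliography}{99}
\bibitem{BCFS} U.~Bader, P.-E.~Caprace, A.~Furman and A.~Sisto,
\emph{Hyperbolic actions of higher-rank lattices in rank-one factors},
arXiv preprint (2022).
\bibitem{Bj} M.~Bj\"orklund, \emph{The asymptotic shape theorem for
generalized first passage percolation}, Ann. Probab. 38 (2010).
\bibitem{Bow} B.~H.~Bowditch, \emph{Coarse median spaces and groups},
Pacific J. Math. 261 (2013).
\bibitem{BFH1} A.~Brown, D.~Fisher and S.~Hurtado, \emph{Zimmer's
conjecture: subexponential growth, measure rigidity, and strong property
(T)}, Ann. of Math. 196 (2022).
\bibitem{BFH2} A.~Brown, D.~Fisher and S.~Hurtado, \emph{Zimmer's
conjecture for non-uniform lattices: escape of mass and growth of
cocycles}, arXiv preprint (2021).
\bibitem{Cor} Y.~de Cornulier, \emph{On lengths on semisimple groups},
J. Topol. Anal. 1 (2009).
\bibitem{CHH} M.~Cowling, U.~Haagerup and R.~Howe, \emph{Almost $L^2$
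matrix coefficients}, J. Reine Angew. Math. 387 (1988).
\bibitem{Dr} A.~Dress, \emph{Trees, tight extensions of metric spaces, and
the cohomological dimension of certain groups}, Adv. Math. 53 (1984).
\bibitem{DH} J.~Dydak and J.~Higes, \emph{Asymptotic cones and
Assouad--Nagata dimension}, Proc. Amer. Math. Soc. 136 (2008).
\bibitem{EF} D.~B.~A.~Epstein and K.~Fujiwara, \emph{The second bounded
cohomology of word-hyperbolic groups}, Topology 36 (1997).
\bibitem{EM} A.~Eskin and C.~McMullen, \emph{Mixing, counting, and
equidistribution in Lie groups}, Duke Math. J. 71 (1993).
\bibitem{Fa} B.~Farb, \emph{Group actions and Helly's theorem}, Adv. Math.
222 (2009).
\bibitem{Gow} W.~T.~Gowers, \emph{Quasirandom groups}, Combin. Probab.
Comput. 17 (2008).
\bibitem{Ha} T.~Haettel, \emph{Hyperbolic rigidity of higher rank
lattices}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem{HM} R.~Howe and C.~C.~Moore, \emph{Asymptotic properties of
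unitary representations}, J. Funct. Anal. 32 (1979).
\bibitem{JL} M.~J\o rgensen and U.~Lang, \emph{A combinatorial higher-rank
hyperbolicity condition}, arXiv preprint (2022).
\bibitem{KS} D.~Kelmer and P.~Sarnak, \emph{Strong spectral gaps for
compact quotients of products of $PSL(2,\R)$}, J. Eur. Math. Soc. 11
(2009).
\bibitem{KM} D.~Kleinbock and G.~A.~Margulis, \emph{Logarithm laws for
flows on homogeneous spaces}, Invent. Math. 138 (1999).
\bibitem{KL} B.~Kleiner and U.~Lang, \emph{Higher rank hyperbolicity},
Invent. Math. 221 (2020).
\bibitem{La} U.~Lang, \emph{Injective hulls of certain discrete metric
spaces and groups}, J. Topol. Anal. 5 (2013).
\bibitem{LMR} A.~Lubotzky, S.~Mozes and M.~S.~Raghunathan, \emph{The word
and Riemannian metrics on lattices of semisimple groups}, Publ. Math.
IH\'ES 91 (2000).
\bibitem{Man} J.~F.~Manning, \emph{Actions of certain arithmetic groups on
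Gromov hyperbolic spaces}, Algebr. Geom. Topol. 8 (2008).
\bibitem{Sh} Y.~Shalom, \emph{Rigidity of commensurators and irreducible
lattices}, Invent. Math. 141 (2000).
\end{thebibliography}

\end{document}
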